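\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,a4}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\Gm}{\widehat{\mathbb G}_{\rm m}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}

\title[Hypersurfaces in positive characteristic]{On the Shafarevich conjecture for hypersurfaces in positive characteristic}
\author{Claude}
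\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge 2$, $d\ge 3$ and $(n,d)\ne(2,3),(2,4),(4,3)$. In every characteristic $p>0$ we construct a dense open subset of the space of smooth hypersurfaces of dimension $n$ and degree $d$ on which the Shafarevich conjecture holds. Over the function field of any normal variety $U$ over a finite field, this subset contains, up to projective equivalence, only finitely many hypersurfaces with non-zero Kodaira--Spencer map, good reduction on $U$ and bounded ramification at infinity. The same holds for ordinary hypersurfaces with big monodromy, while the unrestricted statement is false. The main step is a Torelli theorem: the number of such hypersurfaces with a given Galois representation is bounded in terms of $n$, $d$ and $p$.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $n\ge 2$ and $d\ge 3$ be integers, let $K$ be a number field, and let $S$ be a finite set of places of $K$. The Shafarevich conjecture for hypersurfaces \cite[Conj.1.4]{JL17} predicts that, up to projective equivalence, only finitely many smooth hypersurfaces of degree $d$ in $\P^{n+1}_K$ have good reduction outside $S$.

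\medskip

For $K=\Q$, $n$ large and $d$ large with respect to $n$, Lawrence and Venkatesh \cite{LV20} proved that these hypersurfaces are not Zariski dense. Baldi, Klingler and Ullmo \cite{BKU23} refined this to finiteness outside a proper closed subset which does not depend on $S$. The proofs rest on $p$-adic Hodge theory and on the Ax--Schanuel theorem for complex period maps.

\medskip

Suppose now that $K$ is the function field of a variety $U$ over a finite field. The formulation of the problem has to take three phenomena into account.
\begin{enumerate}
\item[(i)] The Frobenius twists of a hypersurface with good reduction on $U$ again have good reduction on $U$.
\item[(ii)] The Hermite--Minkowski theorem fails unless the wild ramification at infinity is bounded.
\item[(iii)] If the equation is a sum of forms in disjoint sets of variables, Frobenius can be applied to a single summand.
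\end{enumerate}
For curves of genus $\ge 2$ over a one-dimensional base, Szpiro \cite{Szp81} proved finiteness, dealing with (i) by requiring the Kodaira--Spencer map to be non-zero, and with (ii) by requiring semistability. In higher dimension (iii) yields infinite families which escape conditions of this kind (Section~\ref{ss:example}). So one has to remove a closed subset from the space of hypersurfaces. We show that a proper closed subset, independent of $U$, is enough. We are not aware of an earlier result in positive characteristic, even of non-density, for hypersurfaces of general type of dimension $\ge 2$.

\medskip

We fix distinct primes $p$ and $\ell$, and an algebraic closure $\F$ of $\F_p$. Let $H$ be the $\F_p$-scheme of smooth hypersurfaces of degree $d$ in $\P^{n+1}$. For a finitely generated field $K$ of characteristic $p$ and $Y\in H(K)$, let $V(Y)$ be the Galois representation $H^n(Y_{\bar K},\Q_\ell)$. Its dimension is denoted by $b$. The {\it class} of $Y$ is its orbit under $PGL_{n+2}(\bar K)$.

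\begin{definition}\label{defn:sep}
We call $Y$ {\it separably non-isotrivial} if its Kodaira--Spencer map ${\rm Der}(K)\to H^1(Y,T_Y)$ is not zero. We call it {\it ordinary} if the Newton and Hodge polygons of $H^n_{\rm crys}(Y_{\bar K})$ coincide. It has {\it big monodromy} if the Zariski closure of the image of $\Gal(\bar K/K\F)$ in the automorphism group of the primitive part of $V(Y)$ contains the symplectic group ($n$ odd) or the special orthogonal group ($n$ even) of the cup product.
\end{definition}

Let $U$ be a connected normal variety over a finite field, with function field $K$. Let $\bar U$ be a normal compactification of $U$, and let $D$ be an effective Cartier divisor with support $\bar U\setminus U$. Following \cite[Defn.3.6]{EK12}, the ramification of a lisse sheaf on $U$ is bounded by $D$ if, on every smooth curve mapping to $U$, its Swan conductor is at most the pull-back of $D$.

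\begin{definition}\label{defn:S}
The set $\sS(U,D)$ consists of the separably non-isotrivial $Y\in H(K)$ such that $Y$ is the generic fibre of a smooth proper $U$-scheme, and such that the resulting lisse sheaf $V(Y)$ on $U$ has ramification bounded by $D$.
\end{definition}

If $p>b+1$ and $\ell$ is suitably chosen, the condition on ramification is automatic (Section~\ref{ss:tame}). From now on we assume
\begin{equation}\label{eq:nd}
(n,d)\notin\{(2,3),\ (2,4),\ (4,3)\}.
\end{equation}

\begin{thm}\label{thm:main}
There is a dense open subscheme $H^\circ\subset H$, stable under $PGL_{n+2}$, with the following property. For all $U$ and $D$, the $Y\in\sS(U,D)$ such that
\begin{itemize}
\item[(a)] $Y\in H^\circ(K)$, or
\item[(b)] $Y$ is ordinary and has big monodromy,
\end{itemize}
fall into finitely many classes.
\end{thm}

There is no condition on $p$; it may be $2$, and it may divide $d$. As in \cite{LV20}, one first observes that only finitely many semisimple Galois representations occur. Here this follows from Deligne's finiteness theorem \cite{EK12}, extended to normal varieties by Esnault \cite{Esn17}. The substance of the paper is the following Torelli theorem.

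\begin{thm}\label{thm:torelli}
There are a dense open subscheme $H^\circ\subset H$, stable under $PGL_{n+2}$, and an integer $c$, with the following property. Let $K$ be any finitely generated field of characteristic $p$, and let $\rho$ be a semisimple $\ell$-adic Galois representation of $K$. Then the separably non-isotrivial $Y\in H(K)$ which satisfy {\rm (a)} or {\rm (b)}, and for which $V(Y)^{\rm ss}\cong\rho$, fall into at most $c$ classes.
\end{thm}

Two consecutive slopes of the crystalline cohomology of an ordinary $Y$ define a $p$-divisible group, whose isogeny class is determined by $\rho$. Regard $Y$ as a formal arc in the moduli space. We show that, to any given finite order, the isogeny class leaves boundedly many possibilities for the Serre--Tate parameters of this arc. We then show that, on a dense open subset, these parameters determine the origin of the arc up to bounded ambiguity, once the order is large enough.

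The second step uses Chai's global Serre--Tate coordinates \cite{Cha03} and rigidity theorem \cite{Cha08}, together with D'Addezio's parabolicity theorem \cite{DA23}. Rigidity and $p$-adic monodromy were combined before in the study of ordinary Shimura varieties, by van Hoften \cite{vH24} and Jiang \cite{Jia23}. On Shimura varieties, the result closest to Theorem~\ref{thm:torelli} known to us is the Andr\'e--Pink--Zannier theorem of Lam and Shankar \cite{LS25} for ordinary points with big monodromy. The use of jets to bound rational points in characteristic $p$ is familiar from the work of Buium and Voloch \cite{BV96}.

\section{Proof of Theorem~\ref{thm:torelli}}

The letter $L$ always denotes an algebraically closed field containing $\F$.

\subsection{Serre--Tate parameters}
Let $X$ be a smooth geometrically connected variety over a finite field $k\subset\F$. Let $\sG$ be an ordinary $p$-divisible group on $X$, that is, an extension of an \'etale group $\sG^{\rm et}$ by a multiplicative group $\sG^{\rm mult}$. Consider the lisse $\Z_p$-sheaf
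$$N=\Hom\big(T_p\sG^{\rm et},\Hom(\mu_{p^\infty},\sG^{\rm mult})\big),$$
and let $e$ be its rank. For $x\in X(L)$, the deformation space of $\sG_x$ over $L$ is the formal torus $N_x\otimes\Gm$ (see \cite[\S2]{Kat81}). So $\sG$ defines a morphism
$$q_x:\widehat X_x\to N_x\otimes\Gm,$$
where $\widehat X_x$ is the completion of $X_L$ at $x$.

The group $\Lambda(L)=1+tL[[t]]$ is a torsion-free $\Z_p$-module. After a choice of basis, an ordinary $p$-divisible group over $L[[t]]$ has Serre--Tate parameters in $\Lambda(L)$. If $\phi$ is an isogeny between two such groups, with parameters $q$ and $q'$, then $\phi^{\rm mult}\circ q=q'\circ\phi^{\rm et}$. Hence
\begin{equation}\label{eq:isog}
\text{the $\Q_p$-span of the parameters in $\Lambda(L)\otimes\Q$ is an isogeny invariant.}
\end{equation}

For a field $K$ finitely generated over $k$, we write $K^s\supset\F$ for a separable closure. A point $x\in X(K^s)$ has a differential $dx:{\rm Der}(K^s)\to T_xX$.

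\begin{prop}\label{prop:pdiv}
Let $M\subset N$ be a saturated lisse subsheaf such that $M\otimes\Q$ is a direct summand of $N\otimes\Q$. Assume the following.
\begin{enumerate}
\item Every $q_x$ is a closed immersion, and factors through $M_x\otimes\Gm$.
\item $\dim X<{\rm rank}\,M$.
\item Every open subgroup of $\pi_1(X_\F)$ acts absolutely irreducibly on $M\otimes\Q$.
\item At a closed point whose residue field has $Q$ elements, the eigenvalues of Frobenius on $M$ are algebraic numbers with complex absolute values $Q^{\pm1}$.
\end{enumerate}
Then there are a dense open $X^\circ\subset X_\F$ and an integer $c_X$ with the following property. For every $K$ finitely generated over $k$, and every $p$-divisible group $\sG_0$ over $K^s$, there are at most $c_X$ points $x\in X^\circ(K^s)$ such that $dx\ne0$ and $x^*\sG$ is isogenous to $\sG_0$ over $K^s$.
\end{prop}

We keep these assumptions until the end of Section~\ref{ss:jets}. The rigidity theorem is used in the following form.

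\begin{thm}[{Chai, \cite[Thm.4.3]{Cha08}}]\label{thm:chai}
Let $\bM$ be a free $\Z_p$-module of finite rank. Let $G\subset GL(\bM\otimes\Q)$ be a connected algebraic subgroup such that the representation $\bM\otimes\Q$ of $G$ has no trivial subquotient. Let $Z$ be a reduced irreducible closed formal subscheme of the formal torus $\bM\otimes\Gm$ over $L$, stable under an open subgroup of $G(\Q_p)\cap GL(\bM)$. Then $Z=P\otimes\Gm$ for a saturated submodule $P\subset\bM$.
\end{thm}

Assumption (4) serves to provide non-trivial monodromy on subvarieties.

\begin{lem}\label{lem:weights}
Let $W\subset X_L$ be an integral closed subscheme of positive dimension. Then the absolute Galois group of $L(W)$ acts on $M$ through an infinite group.
\end{lem}

\begin{proof}
Suppose not. Take a curve in the smooth locus of $W$, remove its singular points, and pass to a finite \'etale cover. This gives a smooth connected curve over $L$, mapping to $X_L$ with non-zero differential, on which $M$ is constant.

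We spread it out to a morphism $\varphi:\sC\to X$. Here $\sC\to B$ is a smooth family of geometrically connected curves with a section $s$, the base $B$ is a connected smooth variety over a finite field, and $\varphi$ has non-zero differential on every fibre. The sheaf $\varphi^*M$ is isomorphic to the pull-back of $s^*\varphi^*M$ on the generic fibre, hence on the normal scheme $\sC$. Taking a closed fibre, we obtain a curve $\varphi:C\to X$ over a finite field $\F_Q$, with a rational point $y$, such that $d\varphi\ne0$ and $\varphi^*M$ is constant on $C_\F$.

The classes of the extensions $\varphi^*\sG[p^m]$ define a Frobenius invariant element of $\varprojlim_m H^1_{\rm fl}(C_\F,\varphi^*N\otimes\mu_{p^m})$. We apply a morphism $N\to M$ whose restriction to $M$ is multiplication by a power of $p$. This gives a Frobenius invariant element
$$\theta\in M_y\otimes E,\qquad E=\varprojlim_m H^1_{\rm fl}(C_\F,\mu_{p^m}).$$
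Restrict $\theta$ to the completion of $C_\F$ at a point where $d\varphi\neq0$. The result is a non-zero multiple of the Serre--Tate parameter in $M_y\otimes\Lambda(\F)$, which is non-trivial by (1). So $\theta$ is not torsion.

Let $\bar C$ be the smooth compactification of $C$, and let $J$ be its Jacobian. Kummer theory gives an exact sequence
$$0\to T_p\big(J(\F)\big)\to E\to\Z_p^{(\bar C\setminus C)(\F)}.$$
Thus the eigenvalues of the arithmetic Frobenius on $E$ have absolute value $1$ or $Q^{1/2}$. By (4), Frobenius does not have the eigenvalue $1$ on $M_y\otimes E\otimes\Q$. This is a contradiction.
\end{proof}

\subsection{Jets}\label{ss:jets}
For $m\ge1$ we choose, compatibly in $m$, a connected component $I_m$ of the finite \'etale $X_\F$-scheme ${\rm Isom}(N/p^m,(\Z/p^m)^e)$. The limit $I$ of the $I_m$ is a Galois cover of $X_\F$. Its group $\Pi\subset GL_e(\Z_p)$ is the geometric monodromy group of $N$.

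A point $i\in I(L)$ above $x$ identifies $N_x$ with $\Z_p^e$, and $M_x$ with a submodule $\bM\subset\Z_p^e$ which does not depend on $i$. It therefore identifies the image of $q_x$ with a closed formal subscheme
$$\widehat X_i\subset\bM\otimes\Gm\subset\Gm^e,\qquad\text{and}\qquad\widehat X_{gi}=g\widehat X_i\quad\text{for }g\in\Pi.$$

Let $\Lambda_m$ be the affine space over $\F$ whose $L$-points are the elements of $L[t]/(t^{p^m})$ congruent to $1$ modulo $t$. The group $\Lambda_m(L)$ is killed by $p^m$. Hence the subset $\widehat X_i\big(L[t]/(t^{p^m})\big)$ of $\Lambda_m(L)^e$ only depends on the image $i_m$ of $i$ in $I_m$.

\begin{lem}\label{lem:closed}
There is a closed subset $J_m\subset I_m\times\Lambda_m^e$ whose $L$-points, for every $L$, are the pairs $(i_m,\gamma)$ with $\gamma\in\widehat X_i\big(L[t]/(t^{p^m})\big)$.
\end{lem}

\begin{proof}
On $I_m$, the extension $\sG[p^m]$ has a class in $H^1_{\rm fl}(I_m,\mu_{p^m})^e$. Locally for the Zariski topology, this class is represented by units $u_1,\dots,u_e$. For $A=L[t]/(t^{p^m})$ one has
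$$H^1_{\rm fl}(A,\mu_{p^m})=A^\times/L^\times=\Lambda_m(L).$$
So the Serre--Tate parameters of a point $y\in I_m(A)$ with origin $i_m$ are the $u_\alpha(y)/u_\alpha(i_m)$.

By (1), the $du_\alpha$ generate $\Omega^1_{I_m}$. After shrinking and renumbering, we may assume that $u_1,\dots,u_f$ are \'etale coordinates, where $f=\dim X$. Given $(i_m,\gamma)$, there is a unique $y\in I_m(A)$ with origin $i_m$ such that $u_\alpha(y)=u_\alpha(i_m)\gamma_\alpha$ for $\alpha\le f$, and $y$ depends algebraically on $(i_m,\gamma)$. The same equations for $\alpha>f$ cut out $J_m$.
\end{proof}

Let $A_m\subset\Lambda_m^e$ be the open subset of those $\gamma$ which are not congruent to $1$ modulo $t^2$.

\begin{prop}\label{prop:jets}
There are integers $m$ and $c_0$, and a dense open $X^\circ\subset X_\F$, such that for all $L$ and all $\gamma\in A_m(L)$, at most $c_0$ points $i_m\in I_m(L)$ above $X^\circ$ satisfy $(i_m,\gamma)\in J_m$.
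\end{prop}

\begin{proof}
Let $B_m\subset J_m\cap(I_m\times A_m)$ be the set of points which are not isolated in their fibre over $A_m$. It is closed, by semicontinuity of the fibre dimension. It is enough to find $m$ such that $B_m$ does not dominate $X_\F$. Indeed, one then takes for $X^\circ$ the complement of the closure of its image, and uses that the geometric fibres of a quasi-finite morphism of varieties have bounded cardinality. So assume that every $B_m$ dominates $X_\F$.

\medskip

{\it Step 1: an arc with a large orbit.} Since $I_{m+1}\to I_m$ is finite, the affine morphism $I_{m+1}\times A_{m+1}\to I_m\times A_m$ maps $B_{m+1}$ to $B_m$. The generic fibres of the $B_m\to X_\F$ thus form a projective system of non-empty quasi-compact schemes with affine transition maps. Its limit is non-empty. We obtain a field $L$, a point $i\in I(L)$ above the generic point of $X_\F$, and an arc $1\ne\gamma\in\widehat X_i(L[[t]])$, such that for all $m$ the point $i_m$ is not isolated in the closed set
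$$F_m=\{i'\in I_{m,L}\ :\ (i',\gamma\bmod t^{p^m})\in J_m\}.$$

The dimension of $F_m$ at $i_m$ is non-increasing in $m$, so it is equal to some $\delta\ge1$ for $m$ large. For such $m$, a $\delta$-dimensional irreducible component of $F_{m+1}$ through $i_{m+1}$ maps onto a $\delta$-dimensional irreducible component of $F_m$ through $i_m$. At each level there are finitely many of these components, so we can choose a compatible system $W_m$ of them. Let $W\subset X_L$ be their common image. Each $W_m$ is an irreducible component of the preimage of $W$. Therefore
$$\Gamma=\{g\in\Pi\ :\ gW_m=W_m\text{ for all large }m\}$$
is the image in $\Pi$ of the absolute Galois group of $L(W)$. For $g\in\Gamma$ we have $gi_m\in W_m\subset F_m$ for all large $m$. This means that $\gamma$ lies on $\widehat X_{gi}=g\widehat X_i$. Hence
\begin{equation}\label{eq:orbit}
\Gamma\gamma\subset\widehat X_i(L[[t]]).
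\end{equation}

\medskip

{\it Step 2: rigidity applies to $\Gamma$ and to $\Pi$.} The variety $W$ comes from a geometrically integral $W_0\subset X_{L_0}$, where $L_0\subset L$ is finitely generated over $\F$. As $W$ contains the image of $i$, the scheme $W_0$ dominates $X_\F$. Thus $L_0(W_0)$ is a finitely generated extension of $\F(X)$, and its absolute Galois group has open image in $\Pi$. This image contains $\Gamma$ as a normal subgroup.

Let $\mathfrak g\subset\mathfrak p$ be the Lie algebras of the images of $\Gamma$ and $\Pi$ in $GL(\bM)$. We have just seen that $\mathfrak g$ is an ideal of $\mathfrak p$, and $\mathfrak g\ne0$ by Lemma~\ref{lem:weights}. By (3), $\mathfrak p$ acts absolutely irreducibly. So it is the sum of a semisimple Lie algebra and possibly of the scalars, and the same is true of $\mathfrak g$. In particular, $\mathfrak g$ and $\mathfrak p$ are the Lie algebras of connected reductive subgroups of $GL(\bM\otimes\Q)$. The invariants of $\mathfrak g$ form a proper $\mathfrak p$-submodule, so they vanish. Both groups therefore satisfy the hypothesis of Theorem~\ref{thm:chai}.

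Let $\Delta$ be $\Gamma$ or $\Pi$. We deduce the following.
\begin{itemize}
\item[$(*)$] If an arc $\gamma'\ne1$ satisfies $\Delta\gamma'\subset\widehat X_i(L[[t]])$, then $\widehat X_i$ contains $P\otimes\Gm$ for some saturated submodule $0\ne P\subset\bM$ which is stable under an open subgroup of $\Delta$.
\end{itemize}
Indeed, take the Zariski closure of the union of the arcs $g\gamma'$, $g\in\Delta$, in the spectrum of the coordinate ring of $\bM\otimes\Gm$. It is stable under $\Delta$, is contained in $\widehat X_i$, and has positive dimension. Each of its finitely many irreducible components is stable under an open subgroup of $\Delta$. We apply Theorem~\ref{thm:chai} to a component of positive dimension.

\medskip

{\it Step 3: conclusion.} By \eqref{eq:orbit} and $(*)$ for $\Gamma$, the formal scheme $\widehat X_i$ contains a non-trivial formal subtorus. In particular it contains an arc $\gamma'\ne1$ with coordinates in $\Lambda(\F)$. Since $\gamma'$ is defined over $\F$, the set of $i'$ such that $(i',\gamma'\bmod t^{p^m})\in J_m$ is a closed subset of the irreducible $\F$-variety $I_m$. It contains the generic point, above which $i$ lies. So it is all of $I_m$, for every $m$.

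Consequently $\gamma'$ lies on $\widehat X_{gi}$ for all $g\in\Pi$, that is, $\Pi\gamma'\subset\widehat X_i(L[[t]])$. We apply $(*)$ to $\Pi$. By (3), the resulting submodule $P$ is $\bM$. Thus $\dim X\ge{\rm rank}\,M$, which contradicts (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pdiv}]
Let $m$, $c_0$ and $X^\circ$ be as in Proposition~\ref{prop:jets}. Let $x_1,\dots,x_s$ be distinct points of $X^\circ(K^s)$ such that $dx_\nu\ne0$ and $x_\nu^*\sG$ is isogenous to $\sG_0$ for all $\nu$. Let $z_1,\dots,z_h$ be a separating transcendence basis of $K$ over $k$. As $\F$ is infinite, there are $\lambda_1,\dots,\lambda_h\in\F$ such that $\partial=\sum_a\lambda_a\,\partial/\partial z_a$ satisfies $dx_\nu(\partial)\ne0$ for all $\nu$.

Put $L=\bar K$. Since $K^s$ is separable algebraic over $\F(z_1,\dots,z_h)$, the inclusion $K^s\subset L$ lifts uniquely to a homomorphism of $\F$-algebras
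$$\tau:K^s\to L[[t]],\qquad\tau(z_a)=z_a+\lambda_at.$$
The coefficient of $t$ in $\tau$ is $\partial$. So $\tau(x_\nu)\in X(L[[t]])$ is an arc with origin $x_\nu\in X(L)$ and non-zero tangent vector. Choose a point of $I(L)$ above $x_\nu$, and let $\gamma_\nu\in\Lambda(L)^e$ be the Serre--Tate parameters of this arc. By (1), the image of $\gamma_\nu$ in $\Lambda_m(L)^e$ lies in $A_m(L)$.

The $p$-divisible groups on these arcs are all isogenous to $\tau^*\sG_0$. By \eqref{eq:isog}, all coordinates of all the $\gamma_\nu$ lie in one subspace of $\Lambda(L)\otimes\Q$ of dimension $\le e$. So they generate a free $\Z_p$-module of rank $\le e$, whose image in $\Lambda_m(L)$ has at most $p^{me}$ elements. Hence the $\gamma_\nu$ have at most $p^{me^2}$ distinct images in $A_m(L)$. Proposition~\ref{prop:jets} gives $s\le c_0\,p^{me^2}$.
\end{proof}

\subsection{Infinitesimal Torelli}
We return to hypersurfaces, and set
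$$j=\Big\lfloor\frac{n-1}2\Big\rfloor,\qquad w_a=(a+1)d-n-2.$$
Assumption \eqref{eq:nd} is equivalent to $w_j\ge1$. The next lemma is classical in characteristic $0$. We include a proof which also covers the case $p\,|\,d$.

\begin{lem}\label{lem:inf}
Let $Y\in H(L)$ and $0\ne\xi\in H^1(Y,T_Y)$. Then the map
$$H^{n-j-1}(Y,\Omega_Y^{j+1})\to H^{n-j}(Y,\Omega^j_Y)$$
given by cup product with $\xi$ is not zero.
\end{lem}

\begin{proof}
Write $\P=\P^{n+1}_L$. We identify $\Omega_Y^{n-a}$ with $\bigwedge^aT_Y(d-n-2)$, and compute in the algebra $\bigoplus_{a,m}H^a(Y,\bigwedge^aT_Y(m))$, which is commutative up to sign. Let $\varepsilon\in H^1(Y,T_Y(-d))$ be the class of the normal bundle sequence. Up to sign, multiplication by $\varepsilon$ is the boundary map of
$$0\to\Omega_Y^{n-a-1}(m-d)\to\Omega^{n-a}_\P(m)|_Y\to\Omega_Y^{n-a}(m)\to0.$$
Let $1\le a\le n-1$. Bott's formula, which holds in every characteristic \cite[XI, Thm.1.1]{SGA7}, shows that $H^a(Y,\Omega_\P^{n-a}(m)|_Y)=0$ unless $(n,m)=(2a,0)$ or $(n,m)=(2a+1,d)$. Outside these two cases, $\varepsilon$ is injective on $H^a(Y,\Omega_Y^{n-a}(m))$.

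The class $\varepsilon^{a-1}\xi$ lies in this group for $m=n+2-ad$. The first case then reads $a(d-2)=2$, which is excluded by \eqref{eq:nd}. The second reads $(a+1)(d-2)=1$, which is impossible. By induction on $a$,
$$0\ne\varepsilon^{n-1}\xi\in H^n(Y,\sO_Y(n+2-nd)).$$
By Serre duality there is a monomial of degree $(n+1)d-2n-4=w_{n-j-1}+w_j$ whose product with $\varepsilon^{n-1}\xi$ is not zero. We write it as $AB$, where $A$ has degree $w_{n-j-1}$ and $B$ has degree $w_j$. Then $\omega=\varepsilon^{n-j-1}A$ lies in $H^{n-j-1}(Y,\Omega_Y^{j+1})$, and $B\varepsilon^j\xi\omega\ne0$. Hence $\xi\omega\ne0$.
\end{proof}

For $Y\in H(L)$ one has $H^0(Y,T_Y)=0$ \cite[Thm.11.5.2]{KS99}, and $H^0(Y,T_\P|_Y)$ is the Lie algebra of $PGL_{n+2}$. So the sequence
$$0\to{\rm Lie}\,PGL_{n+2}\to T_YH\to H^1(Y,T_Y)$$
is exact. Through each point of $H(\F)$ we take a smooth locally closed subvariety whose tangent space is a complement to ${\rm Lie}\,PGL_{n+2}$. After shrinking these and retaining finitely many of them, we obtain a smooth scheme $\Sigma$ of finite type over $\F$, namely their disjoint union, such that
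\begin{equation}\label{eq:slice}
PGL_{n+2}\times\Sigma\to H_\F\quad\text{is \'etale and surjective.}
\end{equation}
We write $Y_x$ for the hypersurface corresponding to a point $x$ of $\Sigma$. At every geometric point, the Kodaira--Spencer map $T_x\Sigma\to H^1(Y_x,T_{Y_x})$ is injective.

\subsection{The $p$-divisible group of an ordinary family}
Let $X\subset\Sigma$ be a smooth connected locally closed subvariety, which we regard as defined over a finite field $k$. We say that $X$ has big monodromy if its generic fibre does.

\begin{prop}\label{prop:family}
Assume that all $Y_x$, $x\in X$, are ordinary, and that $X$ has big monodromy. Then there are an ordinary $p$-divisible group $\sG$ on $X$ and a subsheaf $M\subset N$ which satisfy the assumptions of Proposition~\ref{prop:pdiv}. Moreover, if $K$ is finitely generated over $k$, and if $x,x'\in X(K)$ satisfy $V(Y_x)^{\rm ss}\cong V(Y_{x'})^{\rm ss}$, then $x^*\sG$ and $x'^*\sG$ are isogenous over $K^s$.
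\end{prop}

\begin{proof}
{\it Construction.} The universal hypersurface lifts to $\Z_p$, with locally free Hodge cohomology and degenerate Hodge spectral sequence \cite[XI, Thm.1.5]{SGA7}. So its $n$-th crystalline cohomology is a locally free $F$-crystal whose formation commutes with base change. The associated $F$-isocrystal is overconvergent \cite[Thm.5]{Ber86}. Let $\sH$ be the pull-back of the crystal to $X$, and let $\sE$ be the pull-back of the overconvergent $F$-isocrystal. By \cite{KM74} and the Weil conjectures, $\sE$ is pure of weight $n$, and has the same characteristic polynomials of Frobenius as the $\ell$-adic cohomology.

As the fibres are ordinary, \cite[Thm.2.4.2]{Kat79} gives a filtration
$$0=\sH_{-1}\subset\sH_0\subset\dots\subset\sH_n=\sH$$
by $F$-crystals, such that $(\sH_a/\sH_{a-1},p^{-a}F)$ is a locally free unit-root $F$-crystal. Let $R_a$ be the corresponding lisse $\Z_p$-sheaf. Then
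$$\sD=(\sH_{j+1}/\sH_{j-1},\,p^{-j}F)$$
is a Dieudonn\'e crystal. On a smooth variety over a perfect field, the contravariant Dieudonn\'e functor is an anti-equivalence \cite[Main Thm.1]{dJ95}. So $\sD$ comes from a $p$-divisible group $\sG$. It is ordinary, and $N=\Hom(R_{j+1},R_j)$.

If $n$ is even, then $j+1=n/2$, and the $(n/2)$-th power of the hyperplane class spans a constant direct summand of $\sD\otimes\Q$ and of $R_{j+1}\otimes\Q$. We let $M\subset N$ consist of the homomorphisms which vanish on it. If $n$ is odd, Poincar\'e duality induces a polarization of $\sG$ and identifies $N$ with $R_j\otimes R_j$. We let $M\subset N$ consist of the symmetric tensors. In both cases $M$ is saturated and $M\otimes\Q$ is a direct summand.

\medskip

{\it Assumption} (1). By the functoriality of Serre--Tate parameters \cite[Thm.2.1]{Kat81}, $q_x$ factors through $M_x\otimes\Gm$. Here isogenies are harmless, as $\widehat X_x$ is reduced.

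By Mazur's theorem \cite[Thm.8.26]{BO78}, applied at every geometric point, the reduction modulo $p$ of $\sH_\bullet$ is opposite to the Hodge filtration ${\rm Fil}^\bullet$ of de Rham cohomology, and the Hodge filtration of $\sG$ is the image of ${\rm Fil}^{j+1}\cap\sH_{j+1}$. So the Kodaira--Spencer map of $\sG$ is the map ${\rm gr}^{j+1}\to{\rm gr}^j\otimes\Omega^1_X$ induced by the Gauss--Manin connection. This is the cup product with the Kodaira--Spencer class of the family \cite[Prop.1.4.1.7]{Kat72}. By Lemma~\ref{lem:inf}, it is non-zero on every non-zero tangent vector of $X$. Such a vector therefore defines a non-trivial deformation of $\sG_x$. Hence $q_x$ is injective on tangent spaces, so it is a closed immersion.

\medskip

{\it Assumption} (2). Let $r(m)$ be the dimension of the part of degree $m$ of
$$\mathsf R=\Q[x_0,\dots,x_{n+1}]/(x_0^{d-1},\dots,x_{n+1}^{d-1}).$$
With $\sigma=(n+2)(d-2)$, the sequence $r(0),\dots,r(\sigma)$ is symmetric and unimodal. The primitive Hodge numbers, which do not depend on the characteristic, are the $r(w_a)$, and $\dim X\le\dim\Sigma=r(d)$.

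If $n$ is even, then $w_{j+1}=\sigma/2$ and $M$ has rank $r(w_j)\,r(\sigma/2)$. This exceeds $r(d)$, because $r(w_j)\ge r(1)>1$ and $r(\sigma/2)\ge r(d)$.

If $n$ is odd, then $M$ has rank $\dim{\rm Sym}^2\mathsf R_{w_j}$, and $2w_j=\sigma-d$. The multiplication ${\rm Sym}^2\mathsf R_{w_j}\to\mathsf R_{\sigma-d}$ is surjective, and its target has dimension $r(d)$. It is not injective: since $d-2\le w_j\le\sigma$, there is a non-zero monomial of degree $w_j$ divisible by $x_0^{d-2}$, and its square is zero.

\medskip

{\it Assumption} (3). Let $\sE'$ be the primitive part of $\sE$. By purity, the underlying overconvergent isocrystal is semisimple \cite[Thm.4.3.1]{AC18}. For compatible pure objects, $\ell$-adic or overconvergent, the neutral component of the geometric monodromy group does not depend on the coefficients \cite[Thm.1.2.1]{DA20}. The monodromy group of $\sE'$ preserves the cup product, and $X$ has big monodromy. So, for dimension reasons, its neutral component is the full symplectic or special orthogonal group.

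By the parabolicity theorem \cite[Thm.1.1.1]{DA23}, the monodromy group of the convergent isocrystal underlying $\sE'$ is the stabilizer of the slope filtration in the monodromy group of $\sE'$. For a unit-root $F$-isocrystal, the monodromy group of the underlying isocrystal is, up to extension of scalars, the Zariski closure of the image of $\pi_1(X_\F)$ \cite[Prop.3.7]{Cre92}. Thus the neutral component of the Zariski closure of $\pi_1(X_\F)$ acts on $M\otimes\Q$ as follows. For $n$ odd, it acts as $GL_{r(w_j)}$ on the symmetric square of the standard representation. For $n$ even, it acts as $GL_{r(w_j)}\times SO_{r(\sigma/2)}$ on the tensor product of the standard representations, where $r(\sigma/2)\ge n+2\ge4$. Both representations are absolutely irreducible, and the neutral component does not change on passing to an open subgroup of $\pi_1(X_\F)$.

\medskip

{\it Assumption} (4). The eigenvalues of Frobenius on $N$ are of the form $(Q\alpha/\beta)^{\pm1}$, where $\alpha$ and $\beta$ are eigenvalues of Frobenius on $\sE$, of slopes $j$ and $j+1$. Both $\alpha$ and $\beta$ have absolute value $Q^{n/2}$.

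\medskip

{\it Isogeny.} We extend $x$ and $x'$ to morphisms $B\to X$, where $B$ is a smooth affine variety with function field $K$. Let $B_\F$ be the base change of $B$ from its field of constants to $\F$. The pure overconvergent $F$-isocrystals $x^*\sE$ and $x'^*\sE$ have the same characteristic polynomials of Frobenius at all closed points of $B$. So they have isomorphic semisimplifications \cite[Prop.A.4.1]{Abe18}.

On $B_\F$, each of them is isomorphic to the pull-back of its semisimplification. Indeed, let $\sE_1\to\sE_2$ be a surjection of pure overconvergent $F$-isocrystals on $B$. It splits if one forgets Frobenius \cite[Thm.4.3.1]{AC18}. On homomorphisms of the underlying isocrystals, the map $\Hom(\sE_2,\sE_1)\to\Hom(\sE_2,\sE_2)$ is therefore a surjection of $F$-isocrystals over the field of constants. Over $\F$ it splits, by the theorem of Dieudonn\'e and Manin. So on $B_\F$ the identity of $\sE_2$ lifts to a section which commutes with Frobenius.

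Thus $x^*\sE$ and $x'^*\sE$ are isomorphic on $B_\F$. An isomorphism respects the slope filtrations, so $x^*\sD$ and $x'^*\sD$ are isogenous on $B_\F$. By \cite[Main Thm.1]{dJ95}, so are $x^*\sG$ and $x'^*\sG$.
\end{proof}

\subsection{End of the proof}
The ordinary locus is open and dense in $H$ \cite{Ill90}, hence in $\Sigma$. By Propositions~\ref{prop:pdiv} and~\ref{prop:family} and noetherian induction, the ordinary locus of $\Sigma$ is a disjoint union of finitely many smooth connected locally closed strata $X$ with the following property: if $X$ has big monodromy, the conclusion of Proposition~\ref{prop:pdiv} holds with $X^\circ=X$. Let $c$ be the sum of the $c_X$ over the strata with big monodromy.

The universal family over $H$ has big monodromy \cite[Thm.11.4.9]{KS99}. By \eqref{eq:slice}, so have the strata which are open in $\Sigma$. The $PGL_{n+2}$-orbits which meet these strata form a dense open subset of $H_\F$. The intersection of its finitely many Galois conjugates descends to $\F_p$, and this defines $H^\circ$.

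Let $Y_1,\dots,Y_s\in H(K)$ be as in Theorem~\ref{thm:torelli}, with distinct classes. We may replace $K$ by a finite separable extension. By \eqref{eq:slice}, we may then assume that $Y_\nu=Y_{x_\nu}$ for distinct points $x_\nu\in\Sigma(K)$. In case (a) we choose $x_\nu$ in an open stratum. In case (b) the point $x_\nu$ lies in some stratum, and this stratum has big monodromy because $Y_\nu$ does. The Kodaira--Spencer map of $Y_\nu$ factors through $dx_\nu$, so $dx_\nu\ne0$. By Proposition~\ref{prop:family}, the $x_\nu$ which lie in a given stratum $X$ have isogenous $p$-divisible groups over $K^s$. By Proposition~\ref{prop:pdiv}, there are at most $c_X$ of them. Hence $s\le c$. \qed

\section{Proof of Theorem~\ref{thm:main}}

We take $H^\circ$ as in Theorem~\ref{thm:torelli}. It is enough to show that the $V(Y)^{\rm ss}$, for $Y\in\sS(U,D)$, fall into finitely many isomorphism classes. This can be checked after extending the scalars to $\bar\Q_\ell$.

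Let $k$ be the field of constants of $U$. Deligne's finiteness theorem (\cite[Thm.1.1]{EK12} for $U$ smooth, \cite[Thm.3.1]{Esn17} for $U$ normal) asserts that, up to twist by characters of $\Gal(\F/k)$, there are only finitely many irreducible lisse $\bar\Q_\ell$-sheaves on $U$ of rank $\le b$ with ramification bounded by $D$. Swan conductors are additive and non-negative, so this applies to the irreducible constituents of the $V(Y)\otimes\bar\Q_\ell$. Each constituent is therefore of the form $V_0\otimes\chi$, where $V_0$ belongs to a fixed finite set and $\chi$ is a character of $\Gal(\F/k)$.

Fix a closed point $u\in U$, and let $Q$ be the cardinality of its residue field. Since $Y$ has a smooth proper model over $U$, the characteristic polynomial of the geometric Frobenius at $u$ on $V(Y)$ has integer coefficients, and its roots have absolute value $Q^{n/2}$ \cite[Cor.3.3.9]{Del80}. There are finitely many such polynomials of degree $b$. So the value of $\chi$ on the Frobenius at $u$ lies in a finite set, and hence so does $\chi$. Thus only finitely many constituents occur. \qed

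\section{Remarks and Comments}\label{sec:comments}

\subsection{The exceptional set is necessary}\label{ss:example}
Assume $d\ge4$ and $p\nmid d$. Put $g_s(x,y)=x^d+y^d+s\,x^{d-2}y^2$, and let $U\subset\mathbb A^1_{\F_p}$ be the open subset of those $s$ for which $g_s$ has no multiple factor. The equation
$$g_s(x_0,x_1)+g_{s'}(x_2,x_3)+x_4^d+\dots+x_{n+1}^d=0$$
defines a family of smooth hypersurfaces over $U\times U$. The monomials $x_0^{d-2}x_1^2$ and $x_2^{d-2}x_3^2$ are linearly independent in the Jacobian ring of the Fermat hypersurface. So the Kodaira--Spencer map is injective on a neighbourhood of $(0,0)$, and this neighbourhood meets each class in a finite set.

The restrictions of the family to the curves $s'=s^{p^m}$, $m\ge1$, are therefore separably non-isotrivial, have good reduction on $U$, and represent infinitely many classes. For $p>b+1$, and $\ell$ as in Section~\ref{ss:tame}, they all lie in $\sS(U,D)$. So one cannot take $H^\circ=H$ in general.

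\subsection{The bound on the ramification}\label{ss:tame}
Assume $p>b+1$, and let $\ell$ be a primitive root modulo $p$. Then the order of $GL_b(\F_\ell)$ is prime to $p$, so $GL_b(\Z_\ell)$ has no non-trivial pro-$p$ subgroup. Every lisse $\Q_\ell$-sheaf of rank $b$ is then tame, and $\sS(U,D)$ consists of all separably non-isotrivial hypersurfaces with good reduction on $U$. For smaller $p$ we do not know whether the bound can be dropped.

\subsection{Equivalence over $K$}
The generic hypersurface has no non-trivial projective automorphism \cite{MM64}. After shrinking $H^\circ$, we may thus assume that $PGL_{n+2}$ acts on it with trivial stabilizers. Two points of $H^\circ(K)$ in the same class are then projectively equivalent over $K$. So in case (a), both theorems hold for $PGL_{n+2}(K)$-orbits.

\subsection{What remains open}
The cases excluded by \eqref{eq:nd} are those of cubic surfaces, quartic surfaces and cubic fourfolds. In the first, the sheaf $M$ is zero. In the other two, its rank is equal to the dimension of the moduli space, so that assumption (2) of Proposition~\ref{prop:pdiv} fails. We make no claim in these cases. Nor does the argument apply to hypersurfaces which are not ordinary, even if they have big monodromy. Finally, the integer $m$ of Proposition~\ref{prop:jets} is obtained by compactness, so we have no explicit description of $H^\circ$ or of $c$.

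\begin{thebibliography}{BKU23}

\bibitem[Abe18]{Abe18} Abe, T.: {\it Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem[AC18]{AC18} Abe, T., Caro, D.: {\it Theory of weights in $p$-adic cohomology}, Amer. J. Math. {\bf 140} (2018).

\bibitem[BKU23]{BKU23} Baldi, G., Klingler, B., Ullmo, E.: {\it On the geometric Zilber--Pink theorem and the Lawrence--Venkatesh method}, Expo. Math. {\bf 41} (2023).

\bibitem[Ber86]{Ber86} Berthelot, P.: {\it G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France {\bf 23} (1986).

\bibitem[BO78]{BO78} Berthelot, P., Ogus, A.: {\it Notes on crystalline cohomology}, Princeton University Press (1978).

\bibitem[BV96]{BV96} Buium, A., Voloch, J. F.: {\it Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. {\bf 103} (1996).

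\bibitem[Cha03]{Cha03} Chai, C.-L.: {\it Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits}, preprint (2003).

\bibitem[Cha08]{Cha08} Chai, C.-L.: {\it A rigidity result for $p$-divisible formal groups}, Asian J. Math. {\bf 12} (2008).

\bibitem[Cre92]{Cre92} Crew, R.: {\it $F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992).

\bibitem[DA20]{DA20} D'Addezio, M.: {\it The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. {\bf 26} (2020).

\bibitem[DA23]{DA23} D'Addezio, M.: {\it Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. {\bf 198} (2023).

\bibitem[dJ95]{dJ95} de Jong, A. J.: {\it Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES {\bf 82} (1995).

\bibitem[Del80]{Del80} Deligne, P.: {\it La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980).

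\bibitem[Esn17]{Esn17} Esnault, H.: {\it A remark on Deligne's finiteness theorem}, Int. Math. Res. Not. (2017), arXiv:1602.09032.

\bibitem[EK12]{EK12} Esnault, H., Kerz, M.: {\it A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. {\bf 37} (2012).

\bibitem[vH24]{vH24} van Hoften, P.: {\it On the ordinary Hecke orbit conjecture}, Algebra Number Theory {\bf 18} (2024).

\bibitem[Ill90]{Ill90} Illusie, L.: {\it Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Birkh\"auser (1990).

\bibitem[JL17]{JL17} Javanpeykar, A., Loughran, D.: {\it Complete intersections: moduli, Torelli, and good reduction}, Math. Ann. {\bf 368} (2017).

\bibitem[Jia23]{Jia23} Jiang, R.: {\it $p$-adic monodromy and mod $p$ unlikely intersections, I}, arXiv:2308.06854.

\bibitem[Kat72]{Kat72} Katz, N.: {\it Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. {\bf 18} (1972).

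\bibitem[Kat79]{Kat79} Katz, N.: {\it Slope filtration of $F$-crystals}, Ast\'erisque {\bf 63} (1979).

\bibitem[Kat81]{Kat81} Katz, N.: {\it Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. {\bf 868} (1981).

\bibitem[KM74]{KM74} Katz, N., Messing, W.: {\it Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. {\bf 23} (1974).

\bibitem[KS99]{KS99} Katz, N., Sarnak, P.: {\it Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc. Colloq. Publ. {\bf 45} (1999).

\bibitem[LS25]{LS25} Lam, Y. H. J., Shankar, A. N.: {\it A characteristic $p$ analogue of the Andr\'e--Pink--Zannier conjecture}, arXiv:2505.12521.

\bibitem[LV20]{LV20} Lawrence, B., Venkatesh, A.: {\it Diophantine problems and $p$-adic period mappings}, Invent. Math. {\bf 221} (2020).

\bibitem[MM64]{MM64} Matsumura, H., Monsky, P.: {\it On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. {\bf 3} (1964).

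\bibitem[SGA7]{SGA7} Deligne, P., Katz, N.: {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. {\bf 340} (1973).

\bibitem[Szp81]{Szp81} Szpiro, L.: {\it Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque {\bf 86} (1981).

\end{thebibliography}

\end{document}
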